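# Semistable sheaves of arbitrary rank and small expected dimension on surfaces with a holomorphic two-form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brussee used the Witten conjecture to produce rank two semistable bundles of small expected dimension on regular surfaces with $p_g>0$, and to compute the rank of the Mukai–Tyurin two-form. We treat all ranks and all irregularities, without gauge theory. On any projective surface with $p_g>0$, slope semistable sheaves exist as soon as the expected dimension reaches the asymptotic corank of the two-form. On a minimal surface of general type with a nodal canonical curve this corank is at most one. There, semistable sheaves of any rank and determinant exist whenever the expected dimension is non-negative.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface with canonical bundle $K$ and $p_g>0$. Fix $r\ge2$, a line bundle $L$ and an ample divisor $H$. Let $M(c)$ be the Gieseker moduli space of sheaves of rank $r$, determinant $L$ and $c_2=c$. Its expected dimension is
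$$\operatorname{vd}(c)=2rc-(r-1)L^2-(r^2-1)\chi(\mathcal O_X).$$
Write $\operatorname{ad}E$ for the traceless endomorphisms of a bundle $E$. Each $\omega\in H^0(K)$ defines the Mukai–Tyurin form
$$\tau_\omega(u,v)=\int_X\omega\operatorname{tr}(u\cup v),\qquad u,v\in H^1(\operatorname{ad}E).$$
Its *corank* is the dimension of its kernel.

### Previous results

**Rank two.** Let $X$ be regular and of general type, and let $\operatorname{odd}(L)$ be the number of exceptional classes on which $L$ has odd degree. Brussee [B] proved:

- there is a semistable rank two bundle with $\operatorname{vd}\le\operatorname{odd}(L)+3$;
- for $c\gg0$ the generic corank of $\tau_\omega$ is $\operatorname{odd}(L)$ or $\operatorname{odd}(L)+1$.

The second statement extends work of O'Grady [O1] and Li [Li]. Both rest on Witten's formula for the Donaldson series; see [GNY] for algebraic surfaces. Kool, Manschot and Thomas [KMT] recently extended the underlying rank two formula of Mochizuki to irregular surfaces.

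**Existence in higher rank.** Sharp results are known for special surfaces, such as K3 and abelian surfaces (see [Y]). On arbitrary surfaces, stable bundles exist for large $c_2$ [HiL, LQ]. The effective bound of Li and Qin [LQ] depends on $H$ and $L$. Brussee's method would need the higher rank Witten formula conjectured by Mariño–Moore and Göttsche–Kool [MM, GK], which to my knowledge is open. For instance, the rank three existence theorem of van Bree, Gholampour, Jiang and Kool for Azumaya algebras [BGJK] is conditional on a form of that conjecture.

**The two-form in higher rank.** For a smooth canonical curve, O'Grady reduced the corank to a problem on theta characteristics. He stated a conjecture about it and verified it for special degrees [O3, (2.4), (2.5)].

### New results

Suppose $X$ is of general type. Factor the map $X\to X_0$ to the minimal model into blow-ups, and let $\Gamma_i$ be the total transforms of the exceptional curves. Put
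$$b=\sum_i\alpha_i(r-\alpha_i),\qquad \alpha_i\equiv L\cdot\Gamma_i \pmod r,\quad 0\le\alpha_i<r.$$
Thus $b=0$ if $X$ is minimal, and $b=\operatorname{odd}(L)$ if $r=2$.

**Theorem A.** *Let $X$ be of general type, of any irregularity. Suppose $|K_{X_0}|$ contains a reduced curve, possibly reducible, with at most nodes. For all $r$, $L$ and $H$:*

1. *If $\operatorname{vd}(c)\ge b$, there is a $\mu_H$-semistable torsion-free sheaf of rank $r$, determinant $L$ and $c_2=c$.*
2. *There is a $\mu_H$-semistable vector bundle of rank $r$ and determinant $L$ with $\operatorname{vd}\le b+2r-1$.*
3. *For $c\gg0$ and every $\omega\ne0$, the generic corank of $\tau_\omega$ on $M(c)$ is whichever of $b$, $b+1$ has the parity of $\operatorname{vd}(c)$.*

In particular, if $X$ is also minimal and $\gcd(r,L\cdot H)=1$, the moduli space of stable sheaves is non-empty whenever $\operatorname{vd}\ge0$. The hypothesis on the canonical system holds if $|K_{X_0}|$ has no base points.

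Theorem A follows from two more general results. For $\omega\ne0$ with zero divisor $D$, define
$$e(\omega)=\min\{h^0(D,\operatorname{ad}F\otimes K|_D):\ F\text{ a rank }r\text{ bundle on }D,\ \det F\cong L|_D\}.$$
Here $D$ may be non-reduced, and $e(\omega)=0$ if $D$ is empty.

**Theorem B.** *Let $X$ be any smooth projective surface with $p_g>0$.*

1. *The number $e=e(\omega)$ does not depend on $\omega\neq0$. It is the generic corank of $\tau_\omega$ on $M(c)$ for $c\gg0$. In particular $e\equiv\operatorname{vd}(c)\pmod 2$.*
2. *If $\operatorname{vd}(c)\ge e$, there is a $\mu_H$-semistable bundle of rank $r$ and determinant $L$ with $c_2\le c$. Hence there is such a torsion-free sheaf with $c_2=c$.*

**Theorem C.** *Let $D$ be a connected projective nodal curve. Let $\theta$ be a line bundle with $\theta^2\cong\omega_D$, of positive total degree and of non-negative degree on every component. For every $r\ge 2$ and every prescribed determinant there is a rank $r$ bundle $F$ with $h^0(\operatorname{ad}F\otimes\theta)\le1$.*

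For smooth curves of genus at least two, Theorem C solves O'Grady's problem in all ranks and degrees.

For $r=2$, Theorem B and Brussee's corank formula give back his existence theorem. Brussee needs no hypothesis on the canonical curve, and I have not removed that hypothesis from Theorem A in higher rank. Section 6 gives weaker explicit bounds on $e$, one of which holds on every surface with $p_g>0$. I do not prove the higher rank Witten formula.

### Method

Theorem B comes from an integration by parts on a single moduli space with large $c_2$. The resulting identities replace the simple type condition of gauge theory. They are modelled on the generalized Konishi anomaly equations of Cachazo, Douglas, Seiberg and Witten [CDSW], with $\omega$ as the mass term, as in Witten [W]. Viewing Hodge cohomology classes as functions on the shifted tangent complex follows Kapranov [K]. The proofs use no physical input.

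## 2. The corank

Call a bundle $E$ *good* if $H^0(\operatorname{ad}E\otimes K^2)=0$. Multiplying by $\omega$ shows that $H^0(\operatorname{ad}E\otimes K)$ and $H^0(\operatorname{ad}E)$ then vanish too. So the fixed-determinant deformation space $\operatorname{Def}(E)$ is smooth of the expected dimension.

We use two known facts, valid for $c\gg0$.

**(F1)** $M(c)$ is non-empty, irreducible and normal of dimension $\operatorname{vd}(c)$. Its stable locus is a local complete intersection. Its general point is a good $\mu$-stable bundle. See [GL], [O2], [O3, (0.1), (1.1)] and [HL, 9.3.3, 9.4.3].

**(F2)** Suppose $\gcd(r,L\cdot H)=1$. Then there is a universal sheaf $\mathcal E$. A positive multiple of the class $\int_H\big(c_2(\mathcal E)-\frac{r-1}{2r}c_1(\mathcal E)^2\big)$ is the first Chern class of a globally generated line bundle which embeds the locus of $\mu$-stable bundles. See [HL, 4.6.7, §8.2] and [O3, (1.13)]; the positivity is due to Le Potier and Li.

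The next lemma is the reduction used by O'Grady, for an arbitrary divisor $D$.

**Lemma 2.1.** *If $E$ is good, the generic corank of $\tau_\omega$ on $\operatorname{Def}(E)$ is $e(\omega)$.*

*Proof.* By Serre duality, the kernel of $\tau_\omega$ is the kernel of
$$\omega:H^1(\operatorname{ad}E)\to H^1(\operatorname{ad}E\otimes K).$$
Since $H^0(\operatorname{ad}E\otimes K)=0$, this kernel is $H^0(D,\operatorname{ad}E\otimes K|_D)$.

We have $H^2(\operatorname{ad}E(-D))=H^0(\operatorname{ad}E\otimes K^2)^*=0$. So restriction from $\operatorname{Def}(E)$ to the fixed-determinant versal deformation space of $E|_D$ is a submersion.

For $n\gg0$, any two bundles on $D$ of rank $r$ and determinant $L|_D$ are extensions of $L|_D((r-1)n)$ by $\mathcal O_D(-n)^{r-1}$. Indeed, $r-1$ general sections of a globally generated rank $r$ bundle on a curve are everywhere independent. So any two such bundles lie in an irreducible family. By semicontinuity, the general deformation of $E|_D$ attains the minimum $e(\omega)$. ∎

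**Lemma 2.2.** *Let $\sigma:\hat X\to X$ be the blow-up of a point $x$, with exceptional curve $\Gamma$. Let $\hat L=\sigma^*L(-m\Gamma)$, where $m\equiv\alpha\pmod r$ and $0\le\alpha<r$. Then the invariant of $(\hat X,\hat L)$ is*
$$e(\sigma^*\omega)=e(\omega)+\alpha(r-\alpha).$$

*Proof.* After twisting by a multiple of $\Gamma$ we may assume $m=\alpha$. Take a good stable bundle $E$ on $X$. For an $\alpha$-dimensional quotient $Q$ of the fibre $E_x$, put
$$\hat E=\ker(\sigma^*E\to Q\otimes\mathcal O_\Gamma).$$
This bundle has determinant $\hat L$ and $c_2=c_2(E)-\binom\alpha2$. Its expected dimension therefore exceeds that of $E$ by $\alpha(r-\alpha)$. It is good, because sections of $\operatorname{ad}E\otimes K^2$ extend across $x$.

The inclusion $\sigma_*\hat E\subset(\sigma_*\hat E)^{\vee\vee}=E$ recovers $(E,Q)$. Thus the Grassmann bundle $G\to\operatorname{Def}(E)$ of such pairs maps, locally and injectively, to the manifold $\operatorname{Def}(\hat E)$ of the same dimension. This map is a local isomorphism.

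Grassmannians have no holomorphic forms of positive degree, so the form $\tau_{\sigma^*\omega}$ on $G$ is pulled back from $\operatorname{Def}(E)$. To identify it, trivialize the family of bundles near $x$ and keep $Q$ constant. The Kodaira–Spencer classes of $E$ and $\hat E$ then have common Dolbeault representatives vanishing near $x$. So the form is the pullback of $\tau_\omega$. Now apply Lemma 2.1 on both surfaces. ∎

## 3. Integration by parts on the moduli space

In this section $\gcd(r,L\cdot H)=1$, $k\gg0$, $M=M(k)$ and $d=\operatorname{vd}(k)$. All points of $M$ are $\mu$-stable. Let $\pi:X\times M\to M$ be the projection. Functors applied to complexes are derived, and obvious pullbacks are omitted. Put
$$\mathcal A=R\mathcal Hom(\mathcal E,\mathcal E)_0,\qquad \mathfrak g=R\pi_*\mathcal A.$$
For $p\in X$, let $\mathcal E_p$ and $\mathcal A_p$ be the restrictions to $\{p\}\times M$. All these complexes are perfect.

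### 3.1 Calculus on $\mathfrak g$

Write the traceless part of the Atiyah class of $\mathcal E$ as $\Psi+\Phi$, where
$$\Psi\in H^1(\mathcal A\otimes\Omega_X),\qquad \Phi\in H^1(\mathcal A\otimes\Omega_M)=\operatorname{Hom}(\mathfrak g^\vee[-1],\Omega_M).$$
The complex $\mathfrak g^\vee[-1]$ is the standard obstruction theory of $M$ [HT, §4]. It is locally a complex of bundles in degrees $-1,0$, and $\Phi$ is an isomorphism on $\mathcal H^0$. Its $\mathcal H^{-1}$ is locally a subsheaf of a bundle and vanishes generically by (F1), so it is zero. Therefore
$$\mathfrak g^\vee\cong\Omega_M[1].$$
Under this identification $\Phi$ is the adjunction map $\pi^*\mathfrak g\to\mathcal A$.

The sheaf $\Omega_M$ is torsion-free. Indeed it has projective dimension at most one, $M$ is Cohen–Macaulay, and $\Omega_M$ is locally free in codimension one.

For a perfect complex $G$ on $M$, put
$$\mathcal P^{j,i}(G)=H^i(M,\operatorname{Sym}^j\mathfrak g^\vee\otimes G),\qquad \mathcal P(G)=\bigoplus_{j,i}\mathcal P^{j,i}(G).$$
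We regard its elements as polynomial maps $\mathfrak g\to G$, of degree $j$ and parity $i$. The algebra of functions $\mathcal P=\mathcal P(\mathcal O_M)$ is supercommutative, and
$$\mathcal P^{j,i}=H^{i+j}(M,L\Lambda^j\Omega_M).$$

The polarization maps $\operatorname{Sym}^j\mathfrak g^\vee\to\operatorname{Sym}^{j-1}\mathfrak g^\vee\otimes\mathfrak g^\vee$ define the derivative of a polynomial map. A *vector field* $v\in\mathcal P(\mathfrak g)$ thus acts on $\mathcal P$ as a derivation. Its *divergence* $\operatorname{div}v\in\mathcal P$ is the trace of its derivative. These operations use only the symmetry and duality of the tensor category of perfect complexes. Hence the Leibniz rule, the chain rule and cyclicity of the trace hold, with Koszul signs.

Let $\omega_M$ be the dualizing line bundle. Define
$$\int:\ \mathcal P^{d,0}=H^d(M,L\Lambda^d\Omega_M)\to H^d(M,\omega_M)\to\mathbb C,$$
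and let $\int$ be zero on all other summands.

**Lemma 3.1.** *For every vector field $v$, we have $\int\operatorname{div}v=0$.*

*Proof.* Only $v\in\mathcal P^{d+1,0}(\mathfrak g)$ matters. It suffices to show that the composite
$$\operatorname{Sym}^{d+1}\mathfrak g^\vee\to\operatorname{Sym}^{d}\mathfrak g^\vee\otimes\mathfrak g^\vee\to\omega_M[d]\otimes\mathfrak g^\vee$$
is zero. Up to shift, it is a morphism $L\Lambda^{d+1}\Omega_M\to\omega_M\otimes\Omega_M$. The source lies in degrees $\le0$ and the target is a sheaf. So the morphism factors through the ordinary exterior power $\Lambda^{d+1}\Omega_M$. That sheaf is torsion and the target is torsion-free. ∎

### 3.2 Tautological functions

Fix a smooth curve $C$ in some multiple of $|H|$. We use the following functions of $x\in\mathfrak g$.

- The quadratic function $\tau_\omega(x)=\int_X\omega\operatorname{tr}(x^2)$, in $\mathcal P^{2,-2}$.
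- The linear function $h(x)=\int_C\operatorname{tr}(\Psi x)$, in $\mathcal P^{1,0}$. It factors through the restriction $\mathfrak g\to R\pi_*(\mathcal A\otimes\mathcal O_C)$.
- For $\eta\in H^0(K)^*=H^{0,2}(X)$, the constant $\nu(\eta)=\int_X\eta\operatorname{tr}(\Psi^2)$, in $\mathcal P^{0,2}=H^2(\mathcal O_M)$.
- The functions $t_n=\operatorname{tr}(\Phi_p^n)\in\mathcal P^{n,0}$, where $\Phi_p:\mathfrak g\to\mathcal A_p$ is restriction to $p$. We have $t_0=r$ and $t_1=0$.

The function $t_n$ is independent of $p$, since it is the $H^0(\mathcal O_X)$ Künneth component of $\operatorname{tr}\Phi^n$. Let $\Theta\in\mathcal P^{2r,0}$ be the coefficient of $z^{2r}$ in
$$\exp\Big(\sum_{n\ge1}(-1)^{n-1}t_nz^n/n\Big).\tag{1}$$

Let $\rho:\tilde M\to M$ be a projective resolution. Pullback sends $\mathcal P^{j,i}$ to $H^{i+j}(\tilde M,\Omega^j)$. The map $\Lambda^d\Omega_M\to\omega_M$ factors through the trace $\rho_*\omega_{\tilde M}\to\omega_M$. So $\int$ is integration over $\tilde M$, up to a nonzero constant.

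Let $\kappa\in H^4(X\times\tilde M,\mathbb Q)$ be the degree four part of $\operatorname{ch}(\mathcal E)\exp(-c_1(\mathcal E)/r)$. Traces of powers of the Atiyah class give the Chern character. Hence, up to nonzero constants:

- $\rho^*\tau_\omega=\int_X\omega\kappa$, which is the Mukai–Tyurin form over the locus of good bundles;
- $\rho^*\nu(\eta)=\int_X\eta\kappa$;
- $\rho^*h=\int_C\kappa$;
- $\rho^*\Theta=c_{2r}\big(\mathcal E_p\otimes(\det\mathcal E_p)^{-1/r}\big)$, a rational Chern class on $\tilde M$.

**Lemma 3.2.** *If $e=e(\omega)$ and $d=2a+e$, then $\int\tau_\omega^a\,\nu(\bar\omega)^a\,h^e\ne0$.*

*Proof.* Put $\tilde\tau=\rho^*\tau_\omega$. By Lemma 2.1, $\tilde\tau^a$ is a nonzero holomorphic $2a$-form. Since $\kappa$ is real, $\rho^*\nu(\bar\omega)$ is a nonzero multiple of the conjugate of $\tilde\tau$. By (F2), a nonzero multiple of $\rho^*h$ is represented by a semipositive $(1,1)$-form $\beta$ which is positive on a dense open set. The form $\tilde\tau^a\wedge\overline{\tilde\tau^a}\wedge\beta^e$ is non-negative and not identically zero. ∎

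### 3.3 The main identity

Fix $\omega\ne0$ with divisor $D$, and any integer $m\ge0$. For $f\in\mathcal P$ put
$$\langle f\rangle=\int f\,h^m\exp(-\tau_\omega/2),\qquad S=\frac{t_2}{2r}.$$

**Proposition 3.3.** *For all $n,j\ge0$ and $\eta\in H^0(K)^*$,*
$$\langle\Theta^n\,\nu(\eta)^j\rangle=(-1)^n\,\eta(\omega)^j\,\langle S^{rn+j}\rangle.$$

*Proof.* **Step 1: operators at a point.** Let $p\in X^\circ=X\setminus(D\cup C)$. Let $\iota_p:\mathcal O_X\to\mathcal O_p$ be the quotient map. Let $\delta_p:\mathcal O_p\to\mathcal O_X[2]$ be the class whose Serre pairing with $\omega(p)$ is $1$.

Choose local coordinates with $\omega(p)=dz_1\wedge dz_2$. The Koszul resolution shows that $\operatorname{Ext}^*(\mathcal O_p,\mathcal O_p)$ is the exterior algebra on the classes $\epsilon_1,\epsilon_2$ of the coordinate tangent vectors. It also gives $\iota_p\delta_p=\pm\epsilon_1\epsilon_2$, with a universal sign which we absorb into $\epsilon_1$. In $D^b(X)$ we then have
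$$\iota_p\delta_p=\epsilon_1\epsilon_2,\qquad \epsilon_l\iota_p=0.$$
Moreover $\delta_p$ composes to zero with $\mathcal O_X\to\mathcal O_Y$, for any closed subscheme $Y$ missing $p$.

Let $W_l\in\operatorname{Ext}^1(\mathcal E_p,\mathcal E_p)$ be the traceless part of $R\pi_*(\mathcal E\otimes\epsilon_l)$. The $W_l$ anticommute and have square zero, because the $\epsilon_l$ do.

For any perfect complex on $X\times M$, the class induced in this way by $\epsilon_l$ is the component of its Atiyah class in the direction $\partial/\partial z_l$, up to a universal sign. One sees this by restricting the first jet sequence to $\{p\}\times M$. This has two consequences.

First, by the Leibniz rule for Atiyah classes, $R\pi_*(\mathcal A\otimes\epsilon_l)$ is the supercommutator $\operatorname{ad}W_l$. Second,
$$\operatorname{tr}(W_1W_2)=\gamma\,\nu(\eta_p),\qquad \eta_p(\omega')=\omega'(p)/\omega(p),\tag{2}$$
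where $\gamma\neq0$ is a universal constant. We normalize $\nu$ so that $\gamma=1$; the proposition is stated with this normalization.

Put $\xi_p=R\pi_*(\mathcal A\otimes\delta_p):\mathcal A_p\to\mathfrak g[2]$. Applying $R\pi_*(\mathcal A\otimes-)$ to the relations in $D^b(X)$ gives
$$\Phi_p\,\xi_p=\operatorname{ad}W_1\operatorname{ad}W_2,\qquad [W_l,\Phi_p]=0,\tag{3}$$
$$h\,\xi_p=0,\qquad \Phi_q\,\xi_p=0\quad(q\ne p).\tag{4}$$
Naturality of the cup product and the normalization of $\delta_p$ give an identity of morphisms $\mathcal A_p\otimes\mathfrak g\to\mathcal O_M$:
$$\int_X\omega\operatorname{tr}\big(\xi_p(y)\,x\big)=\operatorname{tr}\big(y\,\Phi_p(x)\big).\tag{5}$$

**Step 2: integration by parts.** Let $R\subset\mathcal P$ be the subalgebra generated by $H^*(\mathcal O_M)$ and all the traces
$$\operatorname{tr}(w\Phi_p^n),\qquad p\in X^\circ,\quad n\ge0,\quad w\in\{1,W_1,W_2,W_1W_2\}.$$
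Let $J$ be the ideal of those $f\in R$ with $\langle gf\rangle=0$ for all $g\in R$. We write $\equiv$ for congruence modulo $J$.

Fix $p$, $w$ and $n$. Consider the vector field
$$v=\xi_p\big((w\Phi_p^n)_0\big),$$
where the subscript denotes the traceless part. By (4) it annihilates $h$, and also $\Phi_q$ for $q\ne p$. By (3),
$$v(\Phi_p)=[W_1,[W_2,w\Phi_p^n]]=0.$$
So $v$ annihilates all of $R$. By (5), $v(\tau_\omega/2)=\operatorname{tr}(w\Phi_p^{n+1})$. Applying Lemma 3.1 to $g\,h^m\exp(-\tau_\omega/2)\,v$ for all $g\in R$, we get
$$\operatorname{tr}(w\Phi_p^{n+1})\equiv\operatorname{div}v.\tag{6}$$

**Step 3: the divergence.** Let $\mathsf L_A$ and $\mathsf R_B$ denote left and right multiplication on $\mathcal E_p\otimes\mathcal E_p^\vee$, with Koszul signs. Then $\operatorname{tr}(\mathsf L_A\mathsf R_B)=\operatorname{tr}A\operatorname{tr}B$. By the chain rule, cyclicity of the trace and (3),
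$$\operatorname{div}v=\sum_{i+j=n-1}\operatorname{tr}\Big(\mathsf L_{w\Phi_p^i}\,\mathsf R_{\Phi_p^j}\,\operatorname{ad}W_1\operatorname{ad}W_2\Big).$$
We may take this trace on all of $\mathcal E_p\otimes\mathcal E_p^\vee=\mathcal A_p\oplus\mathcal O_M$, because $\operatorname{ad}W_2$ kills scalars. Since $W_1$ and $W_2$ anticommute,
$$\operatorname{ad}W_1\operatorname{ad}W_2=\mathsf L_{W_1W_2}+\mathsf R_{W_1W_2}-\mathsf L_{W_1}\mathsf R_{W_2}+\mathsf L_{W_2}\mathsf R_{W_1}.$$
Dropping the subscript $p$, equation (6) becomes
$$\begin{aligned}\operatorname{tr}(w\Phi^{n+1})\equiv\sum_{i+j=n-1}\Big(&\operatorname{tr}(wW_1W_2\Phi^i)\operatorname{tr}(\Phi^j)+\operatorname{tr}(w\Phi^i)\operatorname{tr}(W_1W_2\Phi^j)\\&-\operatorname{tr}(wW_1\Phi^i)\operatorname{tr}(W_2\Phi^j)+\operatorname{tr}(wW_2\Phi^i)\operatorname{tr}(W_1\Phi^j)\Big).\end{aligned}\tag{7}$$

**Step 4: solving the recursion.** Take $w=W_1$ or $w=W_2$. Each nonzero term on the right of (7) contains a factor $\operatorname{tr}(W_l\Phi^i)$ with $i<n$. Since $\operatorname{tr}W_l=0$, induction gives $\operatorname{tr}(W_l\Phi^n)\equiv0$ for all $n$.

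Put $s_n=\operatorname{tr}(W_1W_2\Phi_p^n)$. Taking $w=W_1W_2$ and then $w=1$ gives, for $n\ge0$,
$$s_{n+1}\equiv\sum_{i+j=n-1}s_is_j,\qquad t_{n+1}\equiv2\sum_{i+j=n-1}s_it_j.\tag{8}$$
In particular $t_2\equiv2rs_0$. By (2) this says $\nu(\eta_p)\equiv S$ for every $p\in X^\circ$. The $\eta_p$ span $H^0(K)^*$, and $\eta_p(\omega)=1$. Hence
$$\nu(\eta)\equiv\eta(\omega)S\quad\text{for all }\eta.\tag{9}$$

Let $s(z)=\sum s_nz^n$ and $t(z)=\sum t_nz^n$. Then (8) reads $s\equiv S+z^2s^2$ and $t\equiv r+2z^2st$. These recursions have the unique solution
$$1-2z^2s\equiv\sqrt{1-4Sz^2},\qquad t\equiv\frac r{\sqrt{1-4Sz^2}}.$$
Put $u_\pm=\frac12\big(1\pm\sqrt{1-4Sz^2}\big)$. Comparing logarithmic derivatives shows that the series (1) is congruent to $u_+^r$.

We have $u_++u_-=1$ and $u_+u_-=Sz^2$. So $u_+^r+u_-^r$ is a polynomial in $z$ of degree at most $r$. Also $u_-^r=S^rz^{2r}+\cdots$. The coefficient of $z^{2r}$ in $u_+^r$ is therefore $-S^r$, that is,
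$$\Theta\equiv-S^r.\tag{10}$$
The proposition follows from (9) and (10). ∎

## 4. Proof of Theorem B

The statement about the generic corank follows from (F1) and Lemma 2.1. The parity statement follows because a skew form has even rank.

### The coprime case

Assume $\gcd(r,L\cdot H)=1$. Fix $\omega\ne0$. In the notation of §3 take $m=e=e(\omega)$, and write $d=2a+e$.

**Independence of $\omega$.** The polynomial
$$Q(\omega',\eta)=\int\tau_{\omega'}^a\,\nu(\eta)^a\,h^e$$
is homogeneous of degree $a$ in $\omega'$. Apply Proposition 3.3 to $\omega'\neq 0$, with $n=0$ and $j=a$. It gives $Q(\omega',\eta)=\lambda(\omega')\,\eta(\omega')^a$ for some number $\lambda(\omega')$.

For each $\eta$, this formula shows that $\lambda$ is regular and homogeneous of degree zero where $\eta(\omega')\ne0$. So $\lambda$ is a regular function on the projective space $|K|$, hence a constant. By Lemma 3.2 the constant is nonzero. Thus $\rho^*\tau_{\omega'}^a\ne0$ for every $\omega'\ne0$, which means $e(\omega')\le e(\omega)$. By symmetry the two are equal.

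**Existence.** Suppose $\operatorname{vd}(c)\ge e$. Choose $k>c$ large and put $n=k-c$. Then
$$2(a-rn)=\operatorname{vd}(c)-e\ge0.$$
Lemma 3.2 says $\langle\nu(\bar\omega)^a\rangle\ne0$, so $\langle S^a\rangle\ne0$ by Proposition 3.3. Choose $\eta$ with $\eta(\omega)=1$. The same proposition gives
$$\langle\Theta^n\nu(\eta)^{a-rn}\rangle=(-1)^n\langle S^a\rangle\ne0.$$
Hence $(\rho^*\Theta)^n\ne0$ in $H^*(\tilde M,\mathbb C)$.

Choose distinct points $p_1,\dots,p_n\in X$. Let $U_i\subset\tilde M$ be the open set of sheaves that are locally free at $p_i$. On $U_i$ the complex $\mathcal E_{p_i}$ is a vector bundle of rank $r$. The Chern classes of a rational twist of a rank $r$ bundle vanish in degrees above $r$, so $\rho^*\Theta$ restricts to zero on $U_i$. It therefore lifts to $H^*(\tilde M,U_i)$, and its $n$-th power lifts to $H^*(\tilde M,\bigcup_i U_i)$.

Since this power is nonzero, the $U_i$ do not cover $\tilde M$. So some $[E]\in M$ fails to be locally free at all $n$ points. The double dual $E^{\vee\vee}$ is a $\mu$-stable bundle with $c_2\le k-n=c$.

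### The general case

As in [B], we blow up a point. Let $\sigma:\hat X\to X$ have exceptional curve $\Gamma$, and put
$$\hat L=\sigma^*L(\Gamma),\qquad H_t=\sigma^*H-t\Gamma,\qquad t_0=1/(r\ell),$$
for an integer $\ell\gg0$. The divisor $r\ell H_{t_0}$ is integral and ample, and its intersection with $\hat L$ is $1$ modulo $r$. So the coprime case applies on $\hat X$.

By Lemma 2.2, $e(\sigma^*\omega)=e(\omega)+r-1$. This proves that $e(\omega)$ is independent of $\omega$.

For fixed $c$, the expected dimension also increases by $r-1$. So if $\operatorname{vd}(c)\ge e$, there is a $\mu_{H_{t_0}}$-stable bundle $\hat E$ with determinant $\hat L$ and $c_2\le c$. Put $E=(\sigma_*\hat E)^{\vee\vee}$. Then $\det E=L$ and
$$\chi(E)\ge\chi(\sigma_*\hat E)\ge\chi(\hat E).$$
Since $\hat L(\hat L-K_{\hat X})=L(L-K)$, Riemann–Roch gives $c_2(E)\le c_2(\hat E)\le c$.

Suppose $E$ is not $\mu_H$-semistable. Then $\hat E$ is $\mu_{H_t}$-unstable for small $t>0$. The standard wall estimate [HL, 4.C.3, 4.C.5] gives some $t\in(0,t_0)$ and a subsheaf $F\subset\hat E$ of intermediate rank such that $\zeta=rc_1(F)-\operatorname{rk}(F)\hat L$ satisfies
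$$\zeta\cdot H_t=0,\qquad -\zeta^2\le\tfrac{r^2}4\big(2rc-(r-1)\hat L^2\big).\tag{11}$$
Write $\zeta=\sigma^*\zeta_0+j\Gamma$. Stability gives $\zeta\cdot H_{t_0}<0$, so $j\ne0$. Hence $\zeta_0\cdot H=-jt$ is a nonzero integer. By the Hodge index theorem,
$$-\zeta^2=j^2-\zeta_0^2\ge(\zeta_0\cdot H)^2\big(t^{-2}-1/H^2\big)\ge r^2\ell^2-1.$$
The bound in (11) does not depend on $\ell$, so this is impossible for large $\ell$. Thus $E$ is $\mu_H$-semistable.

Finally, the kernel of a surjection from $E$ onto $c-c_2(E)$ skyscraper sheaves is $\mu_H$-semistable and has $c_2=c$. ∎

## 5. Proofs of Theorems C and A

Let $D$ and $\theta$ be as in Theorem C. Write $\theta_Y=\deg\theta|_Y$ for a subcurve $Y$. Let $\mathfrak B$ be the stack of rank $r$ bundles $F$ on $D$ with an isomorphism from $\det F$ to the prescribed line bundle. It is smooth of dimension $\delta=-\chi(\operatorname{ad}F)$.

For a line bundle $N$, let $\mathfrak H_N$ be the stack of pairs $(F,\varphi)$ with $F\in\mathfrak B$ and $\varphi\in H^0(\operatorname{ad}F\otimes N)$. The characteristic polynomial
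$$f=y^r+f_2y^{r-2}+\dots+f_r$$
defines the Hitchin map $\mathfrak H_N\to\bigoplus_{i=2}^rH^0(N^i)$. Denote its fibres by $\mathfrak H_{N,f}$.

We will prove
$$\dim\mathfrak H_\theta\le\delta+1.\tag{12}$$
This implies Theorem C. Indeed, over the open substack of $\mathfrak B$ where $h^0(\operatorname{ad}F\otimes\theta)$ is minimal, $\mathfrak H_\theta$ is a vector bundle of that rank.

The first lemma adapts Laumon's count for the nilpotent cone [La] to nodal curves; see also [CL].

**Lemma 5.1.** *If $N$ has the same degree as $\omega_D$ on each component, then $\dim\mathfrak H_{N,f}\le\delta$ for all $f$.*

*Proof.* Scaling $\varphi$ preserves the local fibre dimension and moves $(F,\varphi)$ towards $(F,0)$. By semicontinuity of fibre dimension, it suffices to treat $f=0$.

For nilpotent $\varphi$, the kernels of the powers of $\varphi$ form a flag of subbundles on each component of the normalization. Fix the ranks and degrees of these subbundles. At each node, also fix the relative position of the two flags, that is, their $SL_r$-orbit. There are countably many choices. So it suffices to bound the dimension of the stack of triples $(F,\text{flags},\varphi)$ with these data, where $\varphi$ lowers the flags.

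Deformations of $(F,\text{flags})$ with fixed relative positions are locally trivial. At a node, first use $SL_r$ to fix the pair of flags in the fibre. Then trivialize the flag on each branch by a transformation equal to the identity at the node.

Let $\mathfrak p\subset\operatorname{ad}F$ be the subsheaf preserving the flags, and $\mathfrak n$ the subsheaf lowering them. The deformation complex of the triple is
$$[\,\cdot\,,\varphi]:\ \mathfrak p\to\mathfrak n\otimes N,$$
in degrees $0$ and $1$. This map is generically surjective, because the centralizer of a nilpotent matrix lies in the parabolic algebra of its kernel flag and has the dimension of the Levi factor. So $\mathbb H^2=0$, and the stack has dimension at most $\chi(\mathfrak n\otimes N)-\chi(\mathfrak p)$.

The sheaf $\operatorname{ad}F/\mathfrak p$ is torsion-free, and the trace form identifies $\mathfrak n$ with its dual. By the assumption on degrees and Serre duality,
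$$\chi(\mathfrak n\otimes N)=\chi(\mathfrak n\otimes\omega_D)=-\chi(\operatorname{ad}F/\mathfrak p).$$
The bound is therefore $-\chi(\operatorname{ad}F)=\delta$. ∎

For $f\in\bigoplus_{i=2}^rH^0(\theta^i)$ and a component $Y$ of $D$, let $k_Y$ be the number of distinct roots of $f$ at a general point of $Y$. Put
$$\Sigma(f)=\sum_Y\theta_Y\binom{k_Y}2.$$

**Lemma 5.2.** $\dim\mathfrak H_{\theta,f}\le\delta-\Sigma(f)$.

*Proof.* On each component $Y$, choose $\theta_Y$ distinct smooth points of $D$ at which $f$ has $k_Y$ distinct roots. Let $Z$ be the sum of all these points and put $N=\theta(Z)$. Lemma 5.1 applies to $N$. Also $\mathfrak H_{\theta,f}$ is the closed substack of $\mathfrak H_{N,f}$ where the Higgs field vanishes on $Z$.

Let $T$ be a small analytic neighbourhood of a point in a smooth atlas of $\mathfrak H_{\theta,f}$. Near $p\in Z$, choose a coordinate $z$ and a trivialization of $\theta$. Split the family over $T$ according to the roots of $f(p)$. Then $\varphi$ is block diagonal with $k_Y$ blocks.

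Let $\mathfrak u_p$ be the space of strictly block upper triangular constant matrices. Its dimension is at least $\binom{k_Y}2$. For $u\in\mathfrak u_p$ there is a unique block unipotent upper triangular meromorphic matrix $g$ with
$$g^{-1}\varphi g=\varphi+u/z.$$
To find it, solve $[\varphi,g]=gu/z$ one block superdiagonal at a time. This is possible because $\operatorname{ad}\varphi$ is invertible on the off-diagonal blocks.

Reglue $F$ at $p$, taking the columns of $g$ as the new local frame. The determinant is unchanged. Now $\varphi$ is an $N$-twisted Higgs field on the new bundle, with the same characteristic polynomial and with value $u$ at $p$. Doing this at all points of $Z$ gives a map
$$T\times\prod_{p\in Z}\mathfrak u_p\to\mathfrak H_{N,f}.$$
The preimage of $\mathfrak H_{\theta,f}$ is $T\times\{0\}$, and there the map is the original chart. So over points of $\mathfrak H_{\theta,f}$ it has the same fibres as the chart. The fibre dimension inequality gives
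$$\dim\mathfrak H_{\theta,f}+\sum_p\dim\mathfrak u_p\le\dim\mathfrak H_{N,f}\le\delta.\qquad∎$$

**Lemma 5.3.** *The locally closed set of polynomials $f$ with given numbers $(k_Y)$ has dimension at most $\Sigma(f)+1$.*

*Proof.* Let $\dot f$ be a tangent vector at a smooth point $f$ of this set. At a general point of $Y$, write $f=\prod_j(y-\lambda_j)^{m_j}$. The roots do not split along an arc in the set. So $\dot f$ is divisible by $\prod_j(y-\lambda_j)^{m_j-1}$, which has degree $r-k_Y$. Consequently, if $\dot f_2=\dots=\dot f_{i-1}=0$, then $\dot f_i$ vanishes on each component with $k_Y<i$.

Let $B_i$ be the union of the components with $k_Y\ge i$. The subsheaf of $\omega_D$ vanishing on the other components is $\omega_{B_i}$. Filtering the tangent space by the first nonzero coefficient, we see that its dimension is at most
$$\sum_{i=2}^rh^0(B_i,\omega_{B_i}\otimes\theta^{i-2}).$$

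Let $B=B_i$ meet the rest of $D$ in $n_B$ points. Then $\deg\omega_B=2\theta_B-n_B$. Riemann–Roch and duality give
$$h^0(B,\omega_B\otimes\theta^{i-2})=(i-1)\theta_B-\tfrac12n_B+h^0(B,\theta^{2-i}).$$
The bundle $\theta^{2-i}$ has non-positive degree on every component. So its space of sections on each connected component of $B$ has dimension at most one.

Suppose $B\ne D$. Each connected component of $B$ meets the rest of $D$ in a positive number of points, and this number is even by the degree formula above. So the last two terms add up to at most $0$.

Suppose $B=D$. Then the last two terms add up to $1$ for $i=2$. They add up to $0$ for $i>2$, because $\deg\theta>0$.

Finally, $\sum_i(i-1)\theta_{B_i}=\Sigma(f)$. ∎

Lemmas 5.2 and 5.3 give (12), and so prove Theorem C.

*Proof of Theorem A.* Let $D\in|K_{X_0}|$ be nodal. It is connected because $K_{X_0}$ is nef and big. By adjunction, $\theta=K_{X_0}|_D$ satisfies the hypotheses of Theorem C. So $e\le1$ on $X_0$, for every determinant.

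Repeated use of Lemma 2.2 gives $e\in\{b,b+1\}$ on $X$. Part 3 now follows from Theorem B(1). Since $\operatorname{vd}(c)\equiv e\pmod2$, the inequality $\operatorname{vd}(c)\ge b$ implies $\operatorname{vd}(c)\ge e$. So part 1 follows from Theorem B(2). For part 2, apply Theorem B(2) to the unique $c$ with $b\le\operatorname{vd}(c)\le b+2r-1$. ∎

## 6. Other canonical divisors

The following bounds make Theorem B explicit on every surface with $p_g>0$. They can be made uniform in $L$, and they do not involve $H$.

**Proposition 6.1.** *Let $D=\sum_{j=1}^s m_jY_j$ be any canonical divisor, and let $q=h^1(\mathcal O_X)$.*

1. *If $D$ is reduced, with arbitrary singularities, then $e\le s\lfloor r^2/4\rfloor$.*
2. *In general, $e\le(r^2-1)(p_g+q-1)+\lfloor r^2/4\rfloor\sum_jm_j$.*

*Proof.* Put $\theta=K|_D$.

(1) Choose a smooth point of $D$ on each component. Take $F$ very general, so that for $V=\operatorname{ad}F\otimes\theta$ the number $h^0(V(np))$ is minimal for every $n\in\mathbb Z$ and every chosen point $p$. Sections of $V(np)$ then extend along all first-order deformations of $F$. By Serre duality this means
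$$[H^0(V(np)),H^0(V(-np))]=0.\tag{13}$$
In particular, sections of $V$ commute.

Fix $p$, a local coordinate $z$ and local trivializations. Let $\varphi=z^iA+\cdots$, with $A\neq0$, have the least vanishing order at $p$ among sections of $V$. Suppose another section has expansion $\psi=z^nB+\cdots$, with $B\ne0$ and $n>i$.

For $y\in\mathfrak{sl}_r$, the principal part of $z^{-n-i}[y,\varphi]$ pairs to zero with $H^0(V)$, because $\varphi$ commutes with $H^0(V)$. So it is the principal part of a section of $V(np)$. By (13), $[[y,A],B]=0$ for all $y$. Equivalently,
$$BA\otimes1-A\otimes B-B\otimes A+1\otimes AB=0.$$
Projecting to $\mathfrak{sl}_r\otimes\mathfrak{sl}_r$ gives $A\otimes B+B\otimes A=0$, which is impossible.

So all sections that are nonzero on the component through $p$ have the same order at $p$. Taking leading coefficients embeds the restriction of $H^0(V)$ to that component into an abelian subalgebra of $\mathfrak{sl}_r$. By Schur's theorem on commuting matrices, its dimension is at most $\lfloor r^2/4\rfloor$. Now sum over the components.

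(2) Let $\alpha_j\equiv L\cdot Y_j\pmod r$, with $0\le\alpha_j<r$. Let $Z_j$ be the Cartier divisor of length $m_j$ cut on $D$ by a disc transverse to $Y_j$ at a general point. Put
$$F=\bigoplus_{l=1}^r\mathcal O_D\Big(\sum_{j:\,\alpha_j\ge l}Z_j\Big).$$
The group $\operatorname{Pic}^0(D)$ is divisible, so some twist of $F$ has determinant $L|_D$. Counting the allowed poles gives
$$h^0(\operatorname{ad}F\otimes\theta)\le(r^2-1)h^0(\theta)+\sum_jm_j\alpha_j(r-\alpha_j).$$
The sequence $0\to\mathcal O_X\to K\to\theta\to0$ gives $h^0(\theta)\le p_g+q-1$. ∎
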